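\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Len}{\mathrm{Len}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
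\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Distance and collapse for Ricci-flat metrics]{Distance and collapse in moduli spaces of Ricci-flat metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wang's finite distance conjecture for algebraic families of polarized Calabi--Yau manifolds over bases of any dimension: a boundary point lies at finite Weil--Petersson distance if and only if every local monodromy logarithm annihilates the limiting Hodge line.

More precisely, we bound the diameter of the Ricci-flat metric from above and below by exponentials of the Weil--Petersson distance, with rates that depend only on the dimension. In particular, the Laplace spectrum decays as predicted by the distance conjecture of Ooguri--Vafa.

The lower bound on the distance is Riemannian and comes from localization along geodesics. It shows that in every dimension and for every holonomy, Ricci-flat metrics can only collapse at infinite $L^2$-distance. This remains true along paths that leave the moduli space, as long as the negative part of their Ricci curvature is small in an $L^p$-sense.
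\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article has two aims. The first is to show that a path of Ricci-flat metrics cannot collapse within finite $L^2$-length. The second is to determine the large scale behavior of the Weil--Petersson distance in families of polarized Calabi--Yau manifolds, which settles a conjecture of Wang. The second aim is reached through the first. Our main tool has a parallel in the work of Braun--S\'alamo Candal \cite{BSC} on Lipschitz spacetimes: by localizing along geodesics, a bound on the volume integral of a tensor can replace a pointwise bound in comparison geometry.

\subsection{Background}
The space of Riemannian metrics on a closed manifold carries a natural $L^2$-metric. It induces the Weil--Petersson metric on moduli spaces of Calabi--Yau manifolds, and in Kaluza--Klein theory it is the kinetic term of the moduli fields. It is incomplete in general. For instance, Candelas--Green--H\"ubsch \cite{CGH} found that nodal Calabi--Yau threefolds lie at finite distance. One is thus led to ask which degenerations can be reached by paths of finite length.

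For Einstein four-manifolds, this was studied by Anderson \cite{An}: orbifold points and cusps may form at finite distance, whereas collapse may not. His arguments rest on compactness theorems special to dimension four. In higher dimensions, the general results we know of concern Calabi--Yau manifolds and come from Hodge theory along curves.

The obstacle to a direct approach is a mismatch of norms. The length of a path of metrics controls its velocity only in $L^2$, so the length of a given curve in the manifold may change arbitrarily fast. A similar mismatch is overcome in \cite{BSC}. There, the regularizations of a Lipschitz metric violate a Ricci curvature bound by an error that is small only in $L^p$. The volume measure is disintegrated along geodesics, Markov's inequality discards the geodesics with a large error, and one-dimensional comparison is applied to the others. We use the segment inequality for the velocity of the path and this scheme for the negative part of its Ricci curvature.

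\subsection{Wang's finite distance conjecture}
Let $\X\to S$ be an algebraic family of polarized Calabi--Yau $n$-folds $X_s$, with Ricci-flat metrics $g_s$ in the class of the polarization. Let $\bar S$ be a compactification whose boundary $D$ has simple normal crossings and unipotent local monodromies; see \S\ref{Sub:CY}. At a point $o\in D$, the Hodge line $H^{n,0}(X_s)$ has a limit $F^n_\infty$, on which the monodromy logarithms $N_1,\dots,N_\ell$ of the components of $D$ through $o$ act. We say $o$ lies at \emph{finite distance} if some path in $S$ of finite Weil--Petersson length converges to $o$.

When $S$ is a curve, Wang \cite{Wa97} proved that $o$ lies at finite distance if and only if $N_1F_\infty^n=0$. Through the work of Wang \cite{Wa03}, Rong--Zhang \cite{RZ}, Tosatti \cite{Tos}, and Takayama \cite{Ta}, this is also equivalent to boundedness of $\diam g_s$; see Zhang \cite{Zh} for the resulting completion of the moduli space. Wang conjectured that his criterion holds over bases of any dimension; we follow the formulation in Lee \cite{Lee}. The difficulty is to rule out short paths that approach a corner of $D$ without following a holomorphic curve. Lee proved the conjecture away from a set of codimension two and obtained partial results at the crossing of two divisors for threefolds. We are not aware of further progress.

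\begin{theorem}[Finite distance criterion, \S\ref{Sub:Wang}]\label{Th:A}
For every $o\in D$, the following are equivalent.
\begin{enumerate}
\item The point $o$ lies at finite distance.
\item We have $N_iF^n_\infty=0$ for every $i\in\{1,\dots,\ell\}$.
\item The diameter of $g_s$ is bounded along some sequence in $S$ converging to $o$.
\item The diameter of $g_s$ is bounded for all $s\in S$ near $o$.
\end{enumerate}
\end{theorem}

\subsection{Distance and spectrum}
The distance conjecture of Ooguri--Vafa \cite{OV} predicts that an infinite tower of states becomes exponentially light as one moves far away in moduli space. Grimm--Palti--Valenzuela \cite{GPV} proposed towers of wrapped branes. The Kaluza--Klein tower, whose squared masses are the Laplace eigenvalues $0<\lambda_1\leq\lambda_2\leq\dots$, was studied numerically along a pencil of quintics by Ashmore--Ruehle \cite{AR}. For one-parameter degenerations, its behavior follows from Wang's asymptotics \cite{Wa97} and the sharp diameter bounds of Li--Tosatti \cite{LT}. We obtain a statement that is uniform in all directions.

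\begin{theorem}[Exponential law, \S\ref{Sub:Chain}]\label{Th:B}
There are $\alpha_n,\beta_n>0$, depending only on $n$, with the following property. For every family as above and every $s_0\in S$, there is $C>0$ such that for every $s\in S$ and every $j\geq1$, writing $d:=d_\WP(s_0,s)$,
\begin{align*}
C^{-1}e^{\alpha_n d}&\leq\diam g_s\leq Ce^{\beta_n d},\\
C^{-1}e^{-2\beta_n d}&\leq\lambda_j(g_s)\leq Cj^2e^{-2\alpha_n d}.
\end{align*}
\end{theorem}

One ingredient is the estimate $\Vert\Omega_s\Vert^2\leq C\lambda_1(g_s)^{-n}$ for the Hodge norm of a frame of the extended Hodge line, see Theorem \ref{Th:Spectral}. It uses logarithms of rational functions as test functions. This device goes back to Li--Tosatti \cite{LT} in the one-parameter case and, in spirit, to Yang--Yau \cite{YY}.

\subsection{Collapse and the \texorpdfstring{$L^2$}{L2}-metric}
Let $M$ be a closed connected manifold of dimension $m\geq2$. For a metric $g$, let $\mu_g$ be its volume measure normalized to mass one. The length of a path of metrics $(g_t)_{t\in[0,1]}$ is
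\begin{equation}\label{Eq:Len}
\Len(g_\bullet):=\int_0^1\Vert\dot g_t\Vert_{L^2(\mu_{g_t})}\dd t.
\end{equation}
We call the path \emph{volume preserving} if the measure $\vol_{g_t}$ does not depend on $t$. Lengths in moduli spaces of Einstein metrics are computed along such paths, since their tangent vectors are transverse and traceless \cite[Ch.~12]{Be}.

\begin{theorem}[No collapse at finite distance, Theorems \ref{Th:Volume} and \ref{Th:Diam}]\label{Th:C}
There is $C_m>0$ such that every volume preserving path of length $L$ has the following properties.
\begin{enumerate}
\item If $\Ric_{g_t}\geq-(m-1)$ for every $t$, then the mean of $-\log\mu_{g_t}[B_{g_t}(x,1)]$ over $x\in M$ changes by at most $C_m(1+L)$.
\item If $\Ric_{g_t}\geq0$ for every $t$, then $\log\diam g_t$ changes by at most $C_m(1+L)$.
\item If $\Ric_{g_t}\geq0$ for every $t$ and $L\leq1$, then the Gromov--Hausdorff distance of the endpoints is at most $C_m\,L^{1/(2m+1)}\diam g_0$.
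\end{enumerate}
\end{theorem}

This extends the noncollapsing part of Anderson's picture to all dimensions. It applies, for instance, to moduli spaces of $G_2$- and $\mathrm{Spin}(7)$-metrics. The localization used here is a form of the segment inequality of Cheeger--Colding \cite{CC}. Differentiating averaged distances with its help is an idea of Colding--Naber \cite{CoN}, who applied it to flows on a fixed manifold.

Next, we allow the path to violate the curvature bound. Let $k_g\geq0$ be the negative part of the lowest eigenvalue of $\Ric_g$. The scale invariant \emph{$L^p$-excess} of $g$ is
\[
\exc_p(g):=(\diam g)^2\,\Vert k_g\Vert_{L^p(\mu_g)}.
\]

\begin{theorem}[Spectral estimate under small excess, \S\ref{Sub:Eigen}]\label{Th:D}
For every $p>m/2$, there is $\varepsilon_{m,p}>0$ such that every path of length $L$ with $\exc_p(g_t)\leq\varepsilon_{m,p}$ for every $t$ satisfies, for every $j\geq1$,
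\[
\Big\vert\log\frac{\lambda_j(g_1)}{\lambda_j(g_0)}\Big\vert\leq C_{m,p,j}\,L,\qquad
\Big\vert\log\frac{\diam g_1}{\diam g_0}\Big\vert\leq C_{m,p}\,(1+L).
\]
\end{theorem}

As a consequence, one cannot shorten the way to a distant Calabi--Yau metric by more than a fixed factor by changing the K\"ahler class, or even by giving up the Einstein equation.

\begin{corollary}[Absence of shortcuts, \S\ref{Sub:Short}]\label{Cor:E}
In the setting of Theorem \ref{Th:B}, let $p>n$. Every path of metrics on $X_{s_0}$ with $L^p$-excess at most $\varepsilon_{2n,p}$, from $g_{s_0}$ to a metric isometric to $g_s$, has length at least $c_{n,p}\,d_\WP(s_0,s)-C$. Here $c_{n,p}>0$, and $C$ depends neither on $s$ nor on the path.
\end{corollary}

\begin{remark}[Scope]
Our proof of Theorem \ref{Th:A} uses the Ricci-flat metrics and does not address abstract variations of Hodge structure. The rates in Theorem \ref{Th:B} are not sharp. For general Ricci-flat manifolds, we do not prove the converse of Theorem \ref{Th:C}, namely that infinite distance forces collapse.
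\end{remark}

\subsection{Organization}
Theorem \ref{Th:C} is proved in \S\ref{Sec:Point} and Theorem \ref{Th:D} in \S\ref{Sec:Int}. In \S\ref{Sec:Hodge}, we bound the Hodge norm from below and the Weil--Petersson distance from above. In \S\ref{Sec:Spec}, we compare the Hodge norm with the first eigenvalue. These estimates are combined in \S\ref{Sec:Main}.

\section{Pointwise Ricci curvature bounds}\label{Sec:Point}

\subsection{Framework}
All paths of metrics are piecewise smooth, and $\vert\dot g_t\vert$ is measured with $g_t$. The length \eqref{Eq:Len} does not change if the whole path is multiplied by a constant. In this section, $C$ denotes constants that depend only on $m$.

Almost every pair $(x,y)\in M^2$ is joined by a unique minimizing $g$-geodesic. For a continuous function $u\geq0$, let $I_g[u](x,y)$ be the integral of $u$ along it with respect to arc length. Let $d_t$ be the distance function of $g_t$.

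\begin{lemma}[Variation of distances]\label{Le:Var}
The functions $t\mapsto d_t(x,y)$ are equi-Lipschitz continuous, and for almost every $(t,x,y)$,
\[
\vert\partial_td_t(x,y)\vert\leq\tfrac12\,I_{g_t}[\vert\dot g_t\vert](x,y).
\]
\end{lemma}

\begin{proof}
The first claim holds as $\vert\dot g\vert$ is bounded. Let $\gamma$ be a unit speed minimizing $g_t$-geodesic from $x$ to $y$. The $g_\tau$-length of $\gamma$ is at least $d_\tau(x,y)$, with equality for $\tau=t$. If both sides are differentiable at $t$, their derivatives agree, whence $\partial_td_t(x,y)=\frac12\int\dot g_t(\gamma',\gamma')$.
\end{proof}

\subsection{Localization along rays}
The following is a local form of the segment inequality \cite{CC}.

\begin{lemma}[Distributing an integral over rays]\label{Le:Rays}
Assume $\Ric_g\geq-(m-1)$. Write $\mu:=\mu_g$ and $V(x):=\mu[B(x,1)]$. Then every continuous $u\geq0$ satisfies
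\[
\int_M\frac1{V(x)}\int_{B(x,1)}I_g[u](x,y)\dd\mu(y)\dd\mu(x)\leq C\int_Mu\dd\mu.
\]
\end{lemma}

\begin{proof}
Split $I_g[u](x,y)=I^+(x,y)+I^+(y,x)$, where $I^+(x,y)$ is the integral over the half of the geodesic nearer to $y$. By the Bishop--Gromov inequality, $V(y)\leq CV(x)$ whenever $d(x,y)<1$. By symmetry, it thus suffices to treat $I^+(x,y)$.

Fix $x$ and disintegrate $\mu$ along the rays $\gamma_\xi(r):=\exp_x(r\xi)$, where $\xi$ is a unit vector. Let $h_\xi$ be the density on $\gamma_\xi$, and let $a_\xi$ be the minimum of $1$ and its cut time. Bishop's inequality gives $h_\xi(r)\leq Ch_\xi(s)$ for $r/2\leq s\leq r<a_\xi$. Hence
\[
\int_0^{a_\xi}h_\xi(r)\int_{r/2}^ru(\gamma_\xi(s))\dd s\dd r\leq C\int_0^{a_\xi}u(\gamma_\xi(s))\,h_\xi(s)\dd s.
\]
Integrating over $\xi$, we get $\int_{B(x,1)}I^+(x,\cdot)\dd\mu\leq C\int_{B(x,1)}u\dd\mu$. We divide by $V(x)$ and integrate over $x$. The claim follows from Fubini's theorem, since $\int_{B(z,1)}V^{-1}\dd\mu\leq C$ for every $z$.
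\end{proof}

\subsection{Volume and diameter estimates}
We measure collapse at unit scale by
\[
\mathscr{C}(g):=-\int_M\log\mu_g[B_g(x,1)]\dd\mu_g(x).
\]

\begin{theorem}[No loss of volume]\label{Th:Volume}
Every volume preserving path of length $L$ with $\Ric_{g_t}\geq-(m-1)$ satisfies $\vert\mathscr{C}(g_1)-\mathscr{C}(g_0)\vert\leq C(1+L)$. In particular, for every $\delta\in(0,1)$,
\[
\mu_{g_1}\big[\{x:\mu_{g_1}[B_{g_1}(x,1)]\leq\delta\}\big]\leq\frac{\mathscr{C}(g_0)+C(1+L)}{\log(1/\delta)}.
\]
\end{theorem}

\begin{proof}
Let $\mu$ be the common normalized measure, $V_t(x):=\mu[B_{g_t}(x,1)]$, and
\[
v_t(x):=\int_M(1-d_t(x,y))_+\dd\mu(y).
\]
By the Bishop--Gromov inequality, $C^{-1}V_t\leq v_t\leq V_t$. Therefore the quantity $\mathscr{E}(t):=-\int\log v_t\dd\mu$ differs from $\mathscr{C}(g_t)$ by at most $C$. It is Lipschitz continuous in $t$. As distance spheres are null sets, Lemmas \ref{Le:Var} and \ref{Le:Rays} yield, for almost every $t$,
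\[
\vert\mathscr{E}'(t)\vert\leq\int_M\frac C{V_t(x)}\int_{B_{g_t}(x,1)}\vert\partial_td_t(x,y)\vert\dd\mu(y)\dd\mu(x)\leq C\int_M\vert\dot g_t\vert\dd\mu.
\]
Integration in $t$ proves the first claim. The second is Markov's inequality.
\end{proof}

\begin{theorem}[Diameter and Gromov--Hausdorff estimates]\label{Th:Diam}
Every volume preserving path of length $L$ with $\Ric_{g_t}\geq0$ satisfies
\[
\Big\vert\log\frac{\diam g_1}{\diam g_0}\Big\vert\leq C(1+L).
\]
If $L\leq1$, then moreover $d_{\mathrm{GH}}((M,g_0),(M,g_1))\leq CL^{1/(2m+1)}\diam g_0$.
\end{theorem}

\begin{proof}
Rescale the path so that $\diam g_0=1$. Then $\mathscr{C}(g_0)=0$. Assume $\diam g_1>2$. Every $x$ has $g_1$-distance $\rho\geq\frac12\diam g_1$ from some $y$. The ball $B_{g_1}(x,1)$ lies in the annulus about $y$ with radii $\rho\pm1$, so the Bishop--Gromov inequality gives
\[
\mu[B_{g_1}(x,1)]\leq1-\Big[\frac{\rho-1}{\rho+1}\Big]^m\leq\frac{4m}{\diam g_1}.
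\]
Thus $\log\diam g_1\leq\mathscr{C}(g_1)+\log4m$, which is also true if $\diam g_1\leq 2$. The first claim follows from Theorem \ref{Th:Volume} and time reversal.

Let $L\leq1$. Then $\max_t\diam g_t\leq C\diam g_0$, and we rescale so that this maximum is one. Put $e:=\vert d_1-d_0\vert$. By Lemmas \ref{Le:Var} and \ref{Le:Rays},
\[
\delta:=\iint e\dd\mu\dd\mu\leq CL.
\]
We may assume $0<2\delta\leq1$ and set $r:=(2\delta)^{1/(2m+1)}$. Balls of radius $r$ have measure at least $r^m$ for both $g_0$ and $g_1$. Let $G$ be the set of all $x$ with $\int e(x,\cdot)\dd\mu\leq r^{m+1}$. Markov's inequality gives $\mu[M\setminus G]\leq r^m/2$, so $G$ is $r$-dense for both metrics.

Given $x,x'\in G$, averaging over $B_{g_0}(x',r)$ produces a point $y$ in this ball with $e(x,y)+e(x',y)\leq2r$. Then
\[
d_1(x,x')\leq d_0(x,y)+d_0(y,x')+2r\leq d_0(x,x')+4r.
\]
The same holds with $g_0$ and $g_1$ exchanged. Hence $d_{\mathrm{GH}}\leq4r$.
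\end{proof}

\begin{corollary}[Limits at finite distance]
A volume preserving path $(g_t)_{t\in[0,1)}$ of Ricci-flat metrics with finite length converges in the Gromov--Hausdorff sense, as $t\to1$, to a compact noncollapsed space.
\end{corollary}

\begin{proof}
By Theorem \ref{Th:Diam}, the path has bounded diameter and is Cauchy. Its volume is constant.
\end{proof}

By Cheeger--Naber \cite{ChN}, this limit is smooth away from a closed set of codimension at least four.

\section{Integral Ricci curvature bounds}\label{Sec:Int}

Fix $p>m/2$, and put $\nu:=2p$ and $\nu':=\nu/(\nu-1)$. Constants now depend on $m$ and $p$. If the Ricci curvature is only controlled in $L^p$, Bishop's inequality fails along some geodesics. As in \cite[\S5]{BSC}, we discard those by Markov's inequality and use a one-dimensional estimate on the rest. This recovers an isoperimetric inequality of Gallot \cite{Ga}, from which we deduce Theorem \ref{Th:D}. Localization under integral curvature bounds was developed in general by Caputo--Nobili--Rossi \cite{CNR}.

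\subsection{One-dimensional considerations}
The differential inequality in the next proof is due to Petersen--Wei \cite{PW} and Aubry \cite{Au}.

\begin{lemma}[Densities with small excess]\label{Le:1D}
There is $\delta_{m,p}>0$ with the following property. Let $h$ be a smooth positive probability density on an interval $(a,b)$ of length at most one. Let $k\geq0$ be continuous with
\[
(\log h)''+\frac{\vert(\log h)'\vert^2}{m-1}\leq k,\qquad\int_a^bk^p\,h\leq\delta_{m,p}.
\]
Then every Lipschitz function $u$ on $(a,b)$ satisfies
\[
\inf_{c\in\R}\Big[\int_a^b\vert u-c\vert^{\nu'}h\Big]^{1/\nu'}\leq2^{\nu-1}\int_a^b\vert u'\vert\,h.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be the positive part of $(\log h)'$. As $\nu>m\geq 2$, Young's inequality gives
\[
(\psi^{\nu-1}h)'\leq\Big[(\nu-1)\,k\,\psi^{\nu-2}-\frac{\nu-m}{m-1}\,\psi^\nu\Big]h\leq Ck^ph.
\]
For $w:=h^{1/(\nu-1)}$, we have $\psi^{\nu-1}h=[(\nu-1)(w')_+]^{\nu-1}$. If $\delta_{m,p}$ is small enough, it follows that
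\begin{equation}\label{Eq:Conc}
(w')_+(t)\leq(w')_+(s)+\tfrac14\quad\text{whenever }s<t.
\end{equation}

Let $H(x):=\int_a^xh$. We claim
\begin{equation}\label{Eq:Prof}
\min\{H,1-H\}\leq2^\nu w^\nu=2^\nu h^{\nu'}.
\end{equation}
This is clear where $w\geq1/2$, so let $w(x)<1/2$. As $h$ is a probability density and $b-a\leq1$, there is $y$ with $w(y)\geq1$. After a reflection, we may assume $x<y$. Then $w'>1/2$ somewhere in $(x,y)$, and \eqref{Eq:Conc} forces $w'\geq1/4$ on $(a,x]$. Thus
\[
H(x)\leq4\int_a^xw^{\nu-1}w'\leq\frac4\nu\,w(x)^\nu,
\]
which proves \eqref{Eq:Prof}.

Finally, let $H(x_0)=1/2$ and $c:=u(x_0)$. Write $u-c$ as the integral of $u'$ from $x_0$. By Minkowski's integral inequality, its norm is at most $\int\vert u'\vert\min\{H,1-H\}^{1/\nu'}$. Now apply \eqref{Eq:Prof}.
\end{proof}

\subsection{Localization}
We use the needle decomposition of Klartag \cite[Thm.~1.2]{Kl}, applied to the function $1_E-\mu_g[E]$.

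\begin{theorem}[Needle decomposition]\label{Th:Needle}
Let $E\subset M$ be a Borel set with $0<\mu_g[E]<1$. There are a probability space $(Q,\q)$ and a disintegration $\mu_g=\int_Q\mu_\alpha\dd\q(\alpha)$ such that $\q$-a.e.~$\alpha$ has the following properties.
\begin{enumerate}
\item We have $\mu_\alpha[E]=\mu_g[E]$.
\item The measure $\mu_\alpha$ is the image of a smooth positive probability density $h_\alpha$ on an open interval under a unit speed minimizing geodesic $\gamma_\alpha$.
\item We have $(\log h_\alpha)''+\vert(\log h_\alpha)'\vert^2/(m-1)\leq-\Ric_g(\gamma_\alpha',\gamma_\alpha')$.
\end{enumerate}
\end{theorem}

The last item is stated in \cite{Kl} for a constant lower bound. The densities constructed there are Jacobian determinants along $\gamma_\alpha$, and the inequality is the traced Riccati equation. It therefore holds with the pointwise value of the Ricci tensor.

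For a closed set $E$, let $E_r:=\{0<d(\cdot,E)\leq r\}$ and $\mu^+[E]:=\liminf_{r\to0}\mu[E_r]/r$.

\begin{proposition}[Isoperimetric inequality]\label{Pr:Iso}
Assume $\diam g=1$ and $\exc_p(g)^p\leq\delta_{m,p}/2$. Then every closed set $E$ of measure $v:=\mu_g[E]$ satisfies
\[
\mu_g^+[E]\geq2^{-\nu-1}\min\{v,1-v\}^{1/\nu'}.
\]
\end{proposition}

\begin{proof}
We may assume $0<v<1$ and apply Theorem \ref{Th:Needle}. Let $Q'$ be the set of all $\alpha$ with $\int k_g^p\dd\mu_\alpha\leq\delta_{m,p}$. Markov's inequality gives $\q[Q']\geq1/2$.

Let $u_r:=(1-d(\cdot,E)/r)_+$. For a.e.~$\alpha\in Q'$, Lemma \ref{Le:1D} applied to $u_r\circ\gamma_\alpha$ yields
\[
\frac{\mu_\alpha[E_r]}r\geq2^{1-\nu}\inf_{c\in\R}\Vert u_r-c\Vert_{L^{\nu'}(\mu_\alpha)}.
\]
As $r\to0$, we have $u_r\to1_E$ boundedly. Since $\mu_\alpha[E]=v$, the limit of the infimum is at least $\frac12\min\{v,1-v\}^{1/\nu'}$. We integrate over $Q'$ and use Fatou's lemma.
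\end{proof}

In the rest of this section, $\Vert\cdot\Vert_r$ is the norm of $L^r(\mu_g)$ and $p':=p/(p-1)$.

\begin{corollary}[Sobolev inequality and spectral bounds]\label{Cor:Sob}
Under the hypotheses of Proposition \ref{Pr:Iso}, we have $C^{-1}\leq\lambda_1(g)\leq\lambda_j(g)\leq C_j$ for every $j\geq 1$, and every smooth $u$ satisfies
\begin{equation}\label{Eq:Sob}
\Vert u\Vert_{2p'}^2\leq C_S\big[\Vert\nabla u\Vert_2^2+\Vert u\Vert_2^2\big],\qquad C_S=C_S(m,p).
\end{equation}
\end{corollary}

\begin{proof}
By the coarea formula, Proposition \ref{Pr:Iso} gives $\Vert u\Vert_{\nu'}\leq C\Vert\nabla u\Vert_1$ whenever $0$ is a median of $u$. Applying this to the signed power of $u$ with exponent $2(\nu-1)/(\nu-2)$, we get $\Vert u\Vert_{2p'}\leq C\Vert\nabla u\Vert_2$ for such $u$. This implies \eqref{Eq:Sob} and the bound on $\lambda_1$.

The measure $V(r)$ of a closed ball of radius $r$ is nondecreasing and obeys $(V^{1/\nu})'\geq C^{-1}$ a.e.~as long as $V\leq1/2$. Hence $V(r)\geq C^{-1}r^\nu$ for $r\leq1$. Choose $j+1$ points $x_i$ at mutual distance at least $1/j$. The functions $(1/(2j)-d(x_i,\cdot))_+$ are nonzero on disjoint sets and have Rayleigh quotients at most $C_j$. Thus $\lambda_j\leq C_j$.
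\end{proof}

\subsection{Variation of eigenvalues}\label{Sub:Eigen}
Fix $\varepsilon_{m,p}>0$ with $\varepsilon_{m,p}^p\leq\delta_{m,p}/2$ and $4C_S\,\varepsilon_{m,p}\leq1$.

\begin{lemma}[Reverse H\"older inequality]\label{Le:RH}
Assume $\exc_p(g)\leq\varepsilon_{m,p}$. Let $f$ be an eigenfunction with eigenvalue $\lambda=\lambda_j(g)$ and $\Vert f\Vert_2=1$. Then $\Vert f^2\Vert_2\leq C_j$ and $\Vert\,\vert\nabla f\vert^2\Vert_2\leq C_j\lambda$.
\end{lemma}

\begin{proof}
By scaling, we may assume $\diam g=1$. Let $u$ be either $f^2$ or $\vert\nabla f\vert^2$. Then $\frac12\Delta u\geq-(\lambda+k_g)u$, in the second case by Bochner's formula. Multiplying by $u$ and integrating, we get
\[
\Vert\nabla u\Vert_2^2\leq2\lambda\Vert u\Vert_2^2+2\varepsilon_{m,p}\Vert u\Vert_{2p'}^2.
\]
We insert this into \eqref{Eq:Sob} and absorb the last term. As $\lambda\leq C_j$, this gives $\Vert u\Vert_{2p'}\leq C_j\Vert u\Vert_2$. Interpolating $L^2$ between $L^1$ and $L^{2p'}$ yields $\Vert u\Vert_2\leq C_j\Vert u\Vert_1$, and $\Vert u\Vert_1$ equals $1$ or $\lambda$, respectively.
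\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:D}]
Let $\mathscr{R}_t$ be the Rayleigh quotient of $g_t$. For $f$ and $\lambda$ as in Lemma \ref{Le:RH} with $g=g_t$,
\[
\partial_t\mathscr{R}_t(f)=\int_M\Big[-\dot g_t(\nabla f,\nabla f)+\tfrac12\tr\dot g_t\,\big(\vert\nabla f\vert^2-\lambda f^2\big)\Big]\dd\mu_{g_t}.
\]
By that lemma, its modulus is at most $C_j\lambda\Vert\dot g_t\Vert_2$.

By the min-max principle, $t\mapsto\lambda_j(g_t)$ is Lipschitz continuous. Let $t$ be a point where it and the path are differentiable. Let $W$ be spanned by orthonormal eigenfunctions of $g_t$ for $\lambda_0=0,\dots,\lambda_j$. Then $\lambda_j(g_\tau)\leq\max_W\mathscr{R}_\tau$, with equality for $\tau=t$, and the maximizers for $\tau=t$ are $\lambda_j$-eigenfunctions. A one-sided derivative of this maximum is the derivative at one of its maximizers. Using both sides, we get
\[
\vert\partial_t\log\lambda_j(g_t)\vert\leq C_j\Vert\dot g_t\Vert_2.
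\]
This proves the first claim. The second follows since $\lambda_1(g_t)(\diam g_t)^2$ lies between two positive constants by Corollary \ref{Cor:Sob}.
\end{proof}

\section{Hodge-theoretic considerations}\label{Sec:Hodge}

\subsection{Framework}\label{Sub:CY}
Let $f\colon\X\to S$ be a smooth projective morphism of smooth connected complex quasi-projective varieties, with a relatively ample line bundle $\mathcal{L}$. We assume the fibers $X_s$ are connected, have dimension $n\geq1$, and have trivial canonical bundle. Let $\omega_s\in c_1(\mathcal{L}\vert_{X_s})$ be the K\"ahler form of the Ricci-flat metric $g_s$. Let $\bar S$ be a smooth projective compactification whose boundary $D=\sum D_i$ has simple normal crossings. We assume the local monodromies on $R^nf_*\C$ are unipotent, which can be arranged by a finite base change. From now on, $C$ may depend on the family.

The primitive part $\HH$ of the $n$-th cohomology is a polarized variation of Hodge structure, with Gauss--Manin connection $\nabla$ and Hodge norm $\Vert\cdot\Vert$. Its piece $F^n$ is a line bundle. For a holomorphic $n$-form $\Omega$ on $X_s$, write $\vert\Omega\vert^2:=(\ii)^{n^2}\Omega\wedge\bar\Omega$, so that $\Vert\Omega\Vert^2=\int_{X_s}\vert\Omega\vert^2$. Ricci-flatness means
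\begin{equation}\label{Eq:MA}
\mu_{g_s}=\vert\Omega\vert^2/\Vert\Omega\Vert^2.
\end{equation}
The Weil--Petersson norm of a real tangent vector $\xi+\bar\xi$ of $S$ is given by
\begin{equation}\label{Eq:WP}
\vert\xi+\bar\xi\vert_\WP^2:=-\partial\bar\partial\log\Vert\Omega\Vert^2(\xi,\bar\xi)=\frac{\Vert(\nabla_\xi\Omega)^{n-1,1}\Vert^2}{\Vert\Omega\Vert^2},
\end{equation}
where $\Omega$ is a local frame of $F^n$. It induces a pseudodistance $d_\WP$ on $S$.

\begin{theorem}[Weil--Petersson length as $L^2$-length \cite{Ti,Tod,BCS}]\label{Th:L2}
There is $c_n>0$ such that every piecewise smooth path $s\colon[0,1]\to S$ is covered by diffeomorphisms $\Phi_t\colon X_{s(0)}\to X_{s(t)}$ for which $(\Phi_t^*g_{s(t)})_{t\in[0,1]}$ is a volume preserving path of metrics, whose length is $c_n$ times the Weil--Petersson length of $s$.
\end{theorem}

Here $\Phi_t$ is the flow of the horizontal lift of $\dot s$ with respect to a closed $(1,1)$-form on $\X$ that restricts to $\omega_s$ on each fiber. It preserves the K\"ahler forms, and the velocity of the metric is given by the harmonic Kodaira--Spencer form.

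Let $\bar\HH$ be Deligne's canonical extension of $\HH$ to $\bar S$. The connection has logarithmic poles. Its residue along $D_i$ is the monodromy logarithm up to a constant factor, and we denote it by $N_i$ as well. By Schmid's nilpotent orbit theorem \cite{Sch}, $F^n$ extends to a line subbundle $\bar F^n\subset\bar\HH$. Its fiber at $o\in D$ is the limit $F^n_\infty$.

\begin{definition}[Finite and infinite components]
We call $D_i$ \emph{finite} if $N_i\bar F^n=0$ at every point of $D_i$, and \emph{infinite} otherwise.
\end{definition}

Around any $o\in\bar S$, choose coordinates $z=(z_1,\dots,z_b)$ on a polydisc of radius $2$ in which $D=\{z_1\cdots z_\ell=0\}$, where $\ell\geq0$ and $D_i=\{z_i=0\}$. Let $\Omega$ be a frame of $\bar F^n$ there. For $i\leq\ell$, put $y_i:=-\log\vert z_i\vert$. We set
\begin{align*}
U&:=\{z\notin D:\vert z_j\vert\leq e^{-1}\text{ for every }j\},\\
Y(z)&:=\max\big(\{1\}\cup\{y_i:i\leq\ell,\ D_i\text{ infinite}\}\big).
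\end{align*}
Finitely many sets of the form $U$ cover $S$. We will use two standard facts. They hold for every polarized variation of Hodge structure with unipotent monodromy and $h^{n,0}=1$.

\begin{theorem}[Logarithmic growth \cite{Sch,CKS}]\label{Th:Log}
On the closed unit polydisc minus $D$, every holomorphic section of $\bar\HH$ has Hodge norm at most $C(1+y_1+\dots+y_\ell)^C$. The same bound holds for $\Vert\Omega\Vert^{-1}$.
\end{theorem}

\begin{theorem}[Asymptotics at smooth boundary points {\cite[\S1]{Wa97}}]\label{Th:Poly}
Near a smooth point of $D$ on $D_i$, write $z=(z_i,z')$. Then, locally uniformly in $z'$,
\[
\Vert\Omega\Vert^2=P(y_i,z')+O(\vert z_i\vert\,y_i^n).
\]
Here $P(\cdot,z')$ is a real polynomial whose coefficients are continuous in $z'$. Its degree is the largest $l$ with $N_i^l\Omega(0,z')\neq0$, and its leading coefficient is positive.
\end{theorem}

\subsection{Lower bound on the Hodge norm}

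\begin{proposition}[Growth near infinite components]\label{Pr:Lower}
On $U$, we have $Y^{1/2}\leq C\Vert\Omega\Vert^2$.
\end{proposition}

\begin{proof}
By \eqref{Eq:WP}, $K:=-\log\Vert\Omega\Vert^2$ is plurisubharmonic off $D$. By Theorem \ref{Th:Log}, for every $\varepsilon>0$ the function $K+\varepsilon\log\vert z_1\cdots z_\ell\vert$ is bounded above near $D$, so it extends plurisubharmonically. We apply the sub-mean value inequality on unit tori and let $\varepsilon\to0$. Using all variables, we get $K\leq C_0$ on the closed unit polydisc minus $D$. Using all variables except $z_i$, we get
\begin{equation}\label{Eq:Poisson}
K(z_i,z')-C_0\leq\int_T\big[K(z_i,\zeta)-C_0\big]\dd\pi_{z'}(\zeta)\quad\text{on }U,
\end{equation}
where $T$ is the unit torus in the variables $z'$ and $\pi_{z'}$ is its Poisson measure. The bound $K\leq C_0$ proves the claim where $Y=1$.

Let $D_i$ be infinite, and let $l\geq1$ be maximal such that $N_i^l\Omega$ does not vanish identically on $\{z_i=0\}$. Its zeros meet $\{0\}\times T$ in a closed null set. The densities of $\pi_{z'}$ are uniformly bounded for $z\in U$. Hence there is a compact set $T_0\subset T$ that avoids these zeros and satisfies $\pi_{z'}[T_0]\geq1/2$ for every $z\in U$.

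The points of $\{0\}\times T$ are smooth points of $D$. By Theorem \ref{Th:Poly}, $K(z_i,\zeta)\leq C-\log y_i$ for all $\zeta\in T_0$ and $y_i\geq1$. The integrand in \eqref{Eq:Poisson} is nonpositive, so $K\leq C-\frac12\log y_i$ on $U$.
\end{proof}

\subsection{Upper bound on the distance}
The next lemma is a version of Griffiths' Schwarz lemma whose constant does not depend on the Hodge numbers. The use of iterated Higgs fields follows To--Yeung \cite{TY}.

\begin{lemma}[Schwarz lemma]\label{Le:Schwarz}
For every holomorphic map from the upper half-plane $\{\operatorname{Im}\zeta>0\}$ to $S$, the pullback of the Weil--Petersson metric is at most $n^3\vert\mathrm{d}\zeta\vert^2/(\operatorname{Im}\zeta)^2$.
\end{lemma}

\begin{proof}
Let $\theta$ be the Higgs field in the direction $\partial_\zeta$, let $\sigma_0$ be a local frame of $F^n$, and put $\sigma_j:=\theta^j\sigma_0$ and $a_j:=\Vert\sigma_j\Vert^2/\Vert\sigma_0\Vert^2$. Then $a_0=1$, $a_{n+1}=0$, and $a_1\vert\mathrm{d}\zeta\vert^2$ is the metric in question. Where $\sigma_j\neq0$ and $j\geq1$, Griffiths' curvature formula \cite{Gr} gives
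\[
\partial_\zeta\partial_{\bar\zeta}\log\Vert\sigma_j\Vert^2\geq\frac{\Vert\theta^*\sigma_j\Vert^2-\Vert\theta\sigma_j\Vert^2}{\Vert\sigma_j\Vert^2}\geq\frac{a_j}{a_{j-1}}-\frac{a_{j+1}}{a_j}.
\]
In the last step, we used $\langle\theta^*\sigma_j,\sigma_{j-1}\rangle=\Vert\sigma_j\Vert^2$. By \eqref{Eq:WP}, the same lower bound holds for $\partial_\zeta\partial_{\bar\zeta}\log a_j$.

Let $w_j:=(j!\,a_j)^{1/j}$ and $w:=\max\{w_1,\dots,w_n\}$. At a point where $w=w_j>0$, we have $a_j/a_{j-1}\geq w/j$ and $a_{j+1}/a_j\leq w/(j+1)$. Thus, at this point,
\[
\partial_\zeta\partial_{\bar\zeta}\log w_j\geq\frac w{n^2(n+1)}.
\]
Let $\varrho\vert\mathrm{d}\zeta\vert^2$ be the complete metric with $\partial_\zeta\partial_{\bar\zeta}\log\varrho=\varrho$ on a relatively compact disc. If $w\not\equiv0$ on this disc, $w/\varrho$ has a positive interior maximum, which is also a maximum of some $w_j/\varrho$. It follows that $w\leq n^2(n+1)\varrho$. As the discs exhaust the half-plane, $\varrho$ converges to $1/(2(\operatorname{Im}\zeta)^2)$. Since $a_1\leq w$, the claim follows.
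\end{proof}

\begin{proposition}[Short paths]\label{Pr:Upper}
Given $s_0\in S$, every $z\in U$ satisfies
\[
d_\WP(s_0,z)\leq n^{3/2}\log Y(z)+C.
\]
If $D_1,\dots,D_\ell$ are all finite, the center $o$ lies at finite distance.
\end{proposition}

\begin{proof}
First, replace $y_i$ by $\min\{y_i,\tau\}$ for every infinite $D_i$, keeping all arguments and all other coordinates fixed, and let $\tau$ decrease from $Y(z)$ to $1$. Each smooth piece of this path is the image of a segment $\zeta=\ii\,\tau$ under a holomorphic map from the upper half-plane to $S$. Indeed, the moving coordinates are unimodular multiples of $e^{\ii\zeta}$. By Lemma \ref{Le:Schwarz}, the length of the path is at most $n^{3/2}\log Y(z)$.

Second, do the same for the finite components, starting from $\tau=\max_iy_i$. If $D_i$ is finite, the holomorphic section $\nabla_{z_i\partial_i}\Omega$ of $\bar\HH$ restricts to $N_i\Omega=0$ on $D_i$. Hence $\nabla_{\partial_i}\Omega$ is a holomorphic section of $\bar\HH$. At time $\tau$, all $y_i$ are at most $\tau$, and the moving coordinates have Euclidean speed $e^{-\tau}$. By \eqref{Eq:WP} and Theorem \ref{Th:Log}, the Weil--Petersson speed is at most $C\tau^Ce^{-\tau}$. This is integrable over $[1,\infty)$.

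The path ends in the compact subset $U\cap\{y_1=\dots=y_\ell=1\}$ of $S$, which proves the first claim. For the second, apply the last speed estimate to the path with $z_1=\dots=z_\ell=e^{-\tau}$ and all other coordinates zero.
\end{proof}

\section{Hodge norm and first eigenvalue}\label{Sec:Spec}

We retain the notation of \S\ref{Sub:CY} and prove the following.

\begin{theorem}[Spectral bound on the Hodge norm]\label{Th:Spectral}
For every $s\in U$, we have $\Vert\Omega_s\Vert^2\leq C\lambda_1(g_s)^{-n}$.
\end{theorem}

We will show that $\vert\Omega_s\vert^2$ has bounded density in logarithmic coordinates, and that a spectral gap confines half of its mass to a box of side $C/\lambda_1$ in these coordinates.

\subsection{Domination by logarithmic forms}
We need the toroidalization theorem of Abramovich--Karu \cite[Thm.~2.1]{AK}.

\begin{theorem}[Toroidalization]\label{Th:AK}
Let $\bar\X\to\bar S$ be a surjective morphism of complex projective varieties with geometrically integral generic fiber, and let $Z\subsetneq\bar\X$ be closed. There are modifications $X'\to\bar\X$ and $\beta\colon S'\to\bar S$ with $X'$ and $S'$ smooth, and simple normal crossing divisors $E\subset X'$ and $B\subset S'$, such that the induced map $f'\colon(X',E)\to(S',B)$ is a toroidal morphism and $E$ contains the preimage of $Z$.
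\end{theorem}

We apply it to a projective compactification $\bar\X\to\bar S$ of $f$, with $Z$ the preimage of $D$. Then $E$ contains the preimages of $B$ and of $D$. Locally, $f'$ is a dominant monomial map. Hence the sheaf of relative logarithmic one-forms is locally free of rank $n$. Wedging with pullbacks of top forms identifies its determinant with
\[
\mathcal{K}:=K_{X'}(E)\otimes f'^*K_{S'}(B)^{-1}.
\]
For rational functions $\phi_1,\dots,\phi_r$ on $\X$ and a set $J$ of $n$ indices, let $\mathrm{d}\log\phi_J$ be the wedge product of the forms $\mathrm{d}\log\phi_j$, $j\in J$.

\begin{lemma}[Bounded logarithmic density]\label{Le:Dom}
There are nonzero rational functions $\phi_1,\dots,\phi_r$ on $\X$ and a dense Zariski open set $S^\circ\subset S$ such that for every $s\in S^\circ\cap U$,
\[
\vert\Omega_s\vert^2\leq C\sum_J\big\vert\mathrm{d}\log\phi_J\vert_{X_s}\big\vert^2\quad\text{almost everywhere on }X_s.
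\]
\end{lemma}

\begin{proof}
Let $W\subset S'$ be the preimage of the open unit polydisc. We first claim that $\Omega$ defines a holomorphic section of $\mathcal{K}$ over $f'^{-1}(W)$.

Let $V\Subset W$ be a small coordinate neighborhood, in which $B$ is the zero set of a product $\kappa$ of coordinates. Let $\eta$ generate $K_{S'}(B)$ on $V$, and put $\vartheta:=\kappa\,\beta^*(z_1\cdots z_\ell)$. The top form $\Theta:=\Omega\wedge f'^*\eta$ is holomorphic on $f'^{-1}(V)$ outside a proper analytic subset. Theorem \ref{Th:Log} gives $\Vert\Omega\Vert^2\leq C_\varepsilon\vert\vartheta\vert^{-\varepsilon}$ on $V$ for every $\varepsilon>0$. By Fubini's theorem,
\[
\int_{f'^{-1}(V)}\vert f'^*\vartheta\vert^{2\varepsilon}\,\vert\Theta\vert^2\leq C_\varepsilon\int_V\vert\kappa\vert^{\varepsilon}\,\vert\eta\vert^2<\infty.
\]
Taking $\varepsilon=1$, we see that $(f'^*\vartheta)\,\Theta$ is square integrable, hence holomorphic. So $\Theta$ is meromorphic with poles in $\{f'^*\vartheta=0\}\subset E$. Taking $\varepsilon$ small shows that the poles are at most simple. This proves the claim.

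Each point of $X'$ has regular parameters $x_1,\dots,x_{n+b}$ with $E=\{x_1\cdots x_e=0\}$ nearby. There, the logarithmic one-forms are generated by $\mathrm{d}\log x_j$ for $j\leq e$ and $\mathrm{d}\log(1+x_j)$ for $j>e$. By compactness, there are finitely many rational functions $\phi_j$ such that near each point of $X'$, some $\mathrm{d}\log\phi_J$ generates $\mathcal{K}$. The preimage of the closure of $U$ is a compact subset of $f'^{-1}(W)$. It is therefore covered by finitely many open sets on each of which $\Omega$ is a bounded multiple of some $\mathrm{d}\log\phi_J$. We conclude by restricting to the general fiber of $f'$, which is birational to the corresponding fiber of $f$.
\end{proof}

\subsection{Concentration of rational functions}
Let $\phi$ be a nonzero rational function on $X_s$. Resolve it to a morphism $\tilde\phi\colon\tilde X_s\to\PP^1$, and let $\deg\phi:=\tilde\phi^*\mathcal{O}(1)\cdot\mathcal{L}^{n-1}$, where $\mathcal{L}$ is pulled back to $\tilde X_s$.

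\begin{lemma}[Concentration]\label{Le:Conc}
Let $a$ be a median of $\log\vert\phi\vert$ with respect to $\mu:=\mu_{g_s}$. Then for every $R>0$,
\[
\mu\big[\big\vert\log\vert\phi\vert-a\big\vert\geq R\big]\leq\frac{C\deg\phi}{\lambda_1(g_s)\,R},
\]
where $C$ is independent of $s$ and $\phi$.
\end{lemma}

\begin{proof}
Fix a smooth function $\chi$ on $\R$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. The function $\chi_R(w):=\chi((\log\vert w\vert-a)/R)$ is smooth on $\PP^1$ and has Dirichlet energy at most $C/R$. Let $u:=\chi_R\circ\phi$. Every smooth two-form on $\PP^1$ is cohomologous to its integral times $c_1(\mathcal{O}(1))$. Hence Stokes' theorem on $\tilde X_s$ gives
\[
\int_{X_s}\ii\,\partial u\wedge\bar\partial u\wedge\omega_s^{n-1}=\deg\phi\int_{\PP^1}\ii\,\partial\chi_R\wedge\bar\partial\chi_R.
\]
As the volume of $X_s$ is constant, $\int\vert\nabla u\vert^2\dd\mu\leq C\deg\phi/R$.

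The function $u$ is bounded, and it is smooth outside an analytic set of complex codimension at least two. So it belongs to $W^{1,2}(X_s)$. Its variance is at least $\mu[u=0]\,\mu[u=1]\geq\frac12\mu[\log\vert\phi\vert\geq a+R]$. The Poincar\'e inequality now bounds the upper tail. For the lower tail, replace $\phi$ by $1/\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Spectral}]
Take $\phi_1,\dots,\phi_r$ and $S^\circ$ from Lemma \ref{Le:Dom}. Resolve the rational map $\X\dashrightarrow(\PP^1)^r$ they define. By generic smoothness, we may shrink $S^\circ$ so that for $s\in S^\circ$, each $\phi_j$ restricts to a nonzero rational function on $X_s$, and neither $\deg\phi_j$ nor the mapping degrees of $\phi_J\colon X_s\dashrightarrow(\PP^1)^n$ depend on $s$.

Let $s\in S^\circ\cap U$ and $R:=C_1/\lambda_1(g_s)$. If $C_1$ is large enough, independently of $s$, Lemma \ref{Le:Conc} provides $a_1,\dots,a_r\in\R$ such that
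\[
A:=\big\{\big\vert\log\vert\phi_j\vert-a_j\big\vert<R\text{ for every }j\big\}\subset X_s
\]
satisfies $\mu_{g_s}[A]\geq1/2$. Each $\phi_J$ maps $A$ into a product of $n$ annuli, whose mass for $\vert\mathrm{d}\log w_1\wedge\dots\wedge\mathrm{d}\log w_n\vert^2$ is $CR^n$. By \eqref{Eq:MA}, Lemma \ref{Le:Dom}, and the area formula,
\[
\tfrac12\Vert\Omega_s\Vert^2\leq\int_A\vert\Omega_s\vert^2\leq C\sum_J\int_A\vert\mathrm{d}\log\phi_J\vert^2\leq CR^n.
\]
Both sides of the claimed inequality are continuous in $s$, so it extends to $U$.
\end{proof}

\section{Main results and applications}\label{Sec:Main}

\subsection{The exponential law}\label{Sub:Chain}
On a closed $m$-manifold with nonnegative Ricci curvature, Zhong--Yang \cite{ZY} and Cheng \cite{Ch} proved
\begin{equation}\label{Eq:Cheng}
\frac{\pi^2}{(\diam g)^2}\leq\lambda_1(g)\leq\lambda_j(g)\leq\frac{C_m\,j^2}{(\diam g)^2}.
\end{equation}
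Our estimates now close up into a cycle.

\begin{theorem}[Comparison of Hodge norm, diameter, and distance]\label{Th:Chain}
There is $\beta_n>0$, depending only on $n$, such that given $s_0\in S$, every $s\in U$ satisfies
\begin{align*}
Y(s)^{1/2}&\leq C\Vert\Omega_s\Vert^2, & \Vert\Omega_s\Vert^2&\leq C(\diam g_s)^{2n},\\
\diam g_s&\leq Ce^{\beta_nd_\WP(s_0,s)}, & d_\WP(s_0,s)&\leq n^{3/2}\log Y(s)+C.
\end{align*}
\end{theorem}

\begin{proof}
The first inequality is Proposition \ref{Pr:Lower}. The second follows from Theorem \ref{Th:Spectral} and \eqref{Eq:Cheng}. For the third, take any path in $S$ from $s_0$ to $s$, turn it into a volume preserving path of Ricci-flat metrics by Theorem \ref{Th:L2}, and apply Theorem \ref{Th:Diam}. The fourth is Proposition \ref{Pr:Upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:B}]
Cover $S$ by finitely many sets $U$. The upper bound on the diameter is the third inequality of Theorem \ref{Th:Chain}. The other three give
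\[
\diam g_s\geq C^{-1}Y(s)^{1/(4n)}\geq C^{-1}e^{\alpha_nd_\WP(s_0,s)},\qquad\alpha_n:=\frac1{4n^{5/2}}.
\]
The eigenvalue bounds follow from \eqref{Eq:Cheng}.
\end{proof}

\subsection{The finite distance criterion}\label{Sub:Wang}

\begin{proof}[Proof of Theorem \ref{Th:A}]
We use coordinates centered at $o$. First, assume $D_1,\dots,D_\ell$ are all finite. Then (ii) holds by definition, and (i) holds by Proposition \ref{Pr:Upper}. Since $Y=1$ on $U$, Theorem \ref{Th:Chain} gives (iv), and hence (iii).

Now assume some $D_i$ through $o$ is infinite. Then $Y(s)\to\infty$ as $s\to o$. By Theorem \ref{Th:Chain}, the quantities $\Vert\Omega_s\Vert$, $\diam g_s$, and $d_\WP(s_0,s)$ all tend to infinity as $s\to o$. Thus (i), (iii), and (iv) fail.

It remains to see that (ii) fails as well. Consider the disc on which $z_1=\dots=z_\ell$ and all other coordinates vanish. The canonical extension commutes with pullback to this disc, and the residue there is $N_1+\dots+N_\ell$. If (ii) held, this residue would annihilate $\Omega(o)$. By Theorem \ref{Th:Poly}, $\Vert\Omega\Vert$ would then be bounded near the center of the disc, a contradiction.
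\end{proof}

\subsection{Paths that leave the moduli space}\label{Sub:Short}

\begin{proof}[Proof of Corollary \ref{Cor:E}]
Let $L$ be the length of the given path. By Theorem \ref{Th:B} and Theorem \ref{Th:D} with $m=2n$,
\[
\alpha_n\,d_\WP(s_0,s)-C\leq\log\frac{\diam g_s}{\diam g_{s_0}}\leq C_{2n,p}\,(1+L).
\]
The claim follows with $c_{n,p}:=\alpha_n/C_{2n,p}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000).

\bibitem{An} M. T. Anderson, \emph{The $L^2$ structure of moduli spaces of Einstein metrics on 4-manifolds}, Geom. Funct. Anal. \textbf{2} (1992).

\bibitem{AR} A. Ashmore and F. Ruehle, \emph{Moduli-dependent KK towers and the swampland distance conjecture on the quintic Calabi--Yau manifold}, Phys. Rev. D \textbf{103} (2021).

\bibitem{Au} E. Aubry, \emph{Finiteness of $\pi_1$ and geometric inequalities in almost positive Ricci curvature}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{40} (2007).

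\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BSC} Mathias Braun and M. S\'alamo Candal, \emph{Comparison theory for Lipschitz spacetimes}, arXiv:2603.24195 (2026).

\bibitem{BCS} Matthias Braun, Y.-J. Choi, and G. Schumacher, \emph{K\"ahler forms for families of Calabi--Yau manifolds}, Publ. Res. Inst. Math. Sci. \textbf{56} (2020).

\bibitem{CGH} P. Candelas, P. S. Green, and T. H\"ubsch, \emph{Rolling among Calabi--Yau vacua}, Nuclear Phys. B \textbf{330} (1990).

\bibitem{CNR} E. Caputo, F. Nobili, and T. Rossi, \emph{Comparison estimates on nonsmooth spaces with integrable Ricci lower bounds via localization}, preprint (2025).

\bibitem{CKS} E. Cattani, A. Kaplan, and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986).

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996).

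\bibitem{ChN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem{Ch} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. \textbf{143} (1975).

\bibitem{CoN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. \textbf{176} (2012).

\bibitem{Ga} S. Gallot, \emph{Isoperimetric inequalities based on integral norms of Ricci curvature}, Ast\'erisque \textbf{157--158} (1988).

\bibitem{Gr} P. A. Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{38} (1970).

\bibitem{GPV} T. W. Grimm, E. Palti, and I. Valenzuela, \emph{Infinite distances in field space and massless towers of states}, J. High Energy Phys. (2018), no.~8, 143.

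\bibitem{Kl} B. Klartag, \emph{Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc. \textbf{249} (2017).

\bibitem{Lee} T.-J. Lee, \emph{A Hodge theoretic criterion for finite Weil--Petersson degenerations over a higher dimensional base}, Math. Res. Lett. \textbf{25} (2018).

\bibitem{LT} Y. Li and V. Tosatti, \emph{Diameter bounds for degenerating Calabi--Yau metrics}, J. Differential Geom. \textbf{127} (2024).

\bibitem{OV} H. Ooguri and C. Vafa, \emph{On the geometry of the string landscape and the swampland}, Nuclear Phys. B \textbf{766} (2007).

\bibitem{PW} P. Petersen and G. Wei, \emph{Relative volume comparison with integral curvature bounds}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem{RZ} X. Rong and Y. Zhang, \emph{Continuity of extremal transitions and flops for Calabi--Yau manifolds}, J. Differential Geom. \textbf{89} (2011).

\bibitem{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

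\bibitem{Ta} S. Takayama, \emph{On moderate degenerations of polarized Ricci-flat K\"ahler manifolds}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015).

\bibitem{Ti} G. Tian, \emph{Smoothness of the universal deformation space of compact Calabi--Yau manifolds and its Petersson--Weil metric}, in: Mathematical aspects of string theory, World Scientific, 1987.

\bibitem{TY} W.-K. To and S.-K. Yeung, \emph{Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds}, Ann. of Math. \textbf{181} (2015).

\bibitem{Tod} A. N. Todorov, \emph{The Weil--Petersson geometry of the moduli space of $SU(n\geq3)$ (Calabi--Yau) manifolds I}, Comm. Math. Phys. \textbf{126} (1989).

\bibitem{Tos} V. Tosatti, \emph{Families of Calabi--Yau manifolds and canonical singularities}, Int. Math. Res. Not. (2015).

\bibitem{Wa97} C.-L. Wang, \emph{On the incompleteness of the Weil--Petersson metric along degenerations of Calabi--Yau manifolds}, Math. Res. Lett. \textbf{4} (1997).

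\bibitem{Wa03} C.-L. Wang, \emph{Quasi-Hodge metrics and canonical singularities}, Math. Res. Lett. \textbf{10} (2003).

\bibitem{YY} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{7} (1980).

\bibitem{Zh} Y. Zhang, \emph{Completion of the moduli space for polarized Calabi--Yau manifolds}, J. Differential Geom. \textbf{103} (2016).

\bibitem{ZY} J. Q. Zhong and H. C. Yang, \emph{On the estimate of the first eigenvalue of a compact Riemannian manifold}, Sci. Sinica Ser. A \textbf{27} (1984).

\end{thebibliography}

\end{document}
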